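# Arithmeticity of small ball quotients and of fake projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every minimal surface of general type with $K^2=9\chi$ and $\chi\le 3$ is an arithmetic ball quotient. Together with the enumeration of Prasad–Yeung and Cartwright–Steger, this excludes $p_g=q=2$, $K^2=9$, the last case in the geography of surfaces with $\chi=1$. We also prove that in every dimension a compact ball quotient with the Betti numbers of $\mathbb P^n$ is arithmetic. Hence such manifolds exist only for $n=2$ and $n=4$.

## 1. Introduction

Cancian and Frapporti [CF] study the classification of surfaces of general type with $\chi(\mathcal O)=1$, that is, with $p_g=q$. For $p_g=q=2$, the minimal models of their semi-isogenous mixed surfaces realize $K^2=4,5,6,7,8$. The only other value allowed by the general inequalities is $K^2=9$.

A surface with these invariants would be a *ball quotient*: a manifold $X=\Gamma\backslash\mathbb B^n$, where $\Gamma\subset \mathrm{PU}(n,1)$ is a torsion-free cocompact lattice. Arithmetic lattices of given covolume can be enumerated. The difficulty is that $\mathrm{PU}(2,1)$ also has non-arithmetic lattices, and no general arithmeticity theorem is known for any $\mathrm{PU}(n,1)$. We prove two arithmeticity theorems.

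**Theorem A.** *Let $X=\Gamma\backslash\mathbb B^2$ be a ball quotient with $\chi(\mathcal O_X)\le 3$. Then $\Gamma$ is arithmetic. Equivalently, a non-arithmetic ball quotient surface has Euler number at least $12$.*

**Theorem B.** *Let $X=\Gamma\backslash\mathbb B^n$ be a ball quotient of even dimension $n$. Assume that*

1. *$H^{2i}(X,\mathbb Q)\cap H^{i,i}(X)=\mathbb Q\,K_X^i$ for all $i$;*
2. *$\chi(\mathcal O_X)$ is not divisible by the $n$-th power of a prime.*

*Then $\Gamma$ is arithmetic.*

For $n=2$, Theorem B says that a ball quotient with Picard number one and squarefree $\chi$ is arithmetic.

By a *fake projective space* we mean a ball quotient with the Betti numbers of $\mathbb P^n$.

**Corollary C.** *Every fake projective space is arithmetic. Fake projective spaces exist in dimensions $2$ and $4$ and in no other dimension.*

**Corollary D.** *No ball quotient has the integral homology of $\mathbb P^n$. A compact Kähler manifold of dimension $n\le 6$ with the integral cohomology ring of $\mathbb P^n$ is isomorphic to $\mathbb P^n$.*

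**Corollary E.** *There is no minimal surface of general type with $p_g=q=2$ and $K^2=9$. The invariants of minimal surfaces of general type with $\chi=1$ are exactly the following.*

| $p_g=q$ | $0$ | $1$ | $2$ | $3$ | $4$ |
|---|---|---|---|---|---|
| $K^2$ | $1,\dots,9$ | $2,\dots,9$ | $4,\dots,8$ | $6,\ 8$ | $8$ |

In particular, the surfaces of [CF] realize every possible value of $K^2$ for $p_g=q=2$.

### Previous results and what is new

Klingler [Kl] and Yeung [Y1] proved that fake projective planes are arithmetic. This was the starting point of their classification [PY1, CS1].

Yeung [Y2, Y3] has published the statement that every ball quotient surface with $\chi=1$ is arithmetic, and hence has $q\le 1$. That conclusion has not been generally accepted. Alessandro and Catanese [AC, Introduction] write that the case $p_g=q=2$, $K^2=9$ "is believed not to occur", and that "all the proposed proofs are up to now wrong (including also their amendments)". Du, Jiang and Zhang [DJZ], who classify the cases $K^2=5,6$, count $K^2=9$ among the unknown cases. For $\chi=1$ we therefore claim no priority for the statement of Theorem A. Our contribution there is a short proof independent of the arithmeticity arguments in [Y2, Y3]. To our knowledge the cases $\chi=2,3$ are new.

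In higher dimension, Prasad and Yeung [PY2] proved that *arithmetic* fake projective spaces exist only for $n=2,4$. Corollary C removes the arithmeticity hypothesis. Corollary D removes the two exceptional cases, $n=4$ and $n=6$, from the cohomological characterization of $\mathbb P^n$ in [LW, Deb2]. To our knowledge these results and Theorem B are new.

Theorems A and B use no computer calculation. The corollaries use classification results for arithmetic lattices, which are stated in §6. The one needed for Corollary E is computer-assisted.

### Method

By the integrality theorem of Esnault–Groechenig, as applied by Baldi–Ullmo, a non-arithmetic lattice has a non-trivial unbounded Galois conjugate. This conjugate underlies a variation of Hodge structure. Under the hypotheses of either theorem, we show that its period map is a self-map $f$ of the ball.

The Schwarz lemma then writes $K_X=M+D$, with $M=f^*K_{\mathbb B}$ and both summands semipositive. Galois conjugation of the obstruction to lifting $\Gamma$ to $\mathrm{SL}_{n+1}$ gives a congruence $M\equiv uK_X \pmod{n+1}$. Under our hypotheses these two facts are incompatible.

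Some ingredients have precedents. Comparing Chern classes of a Galois conjugate with $K_X$ is part of the proofs for fake projective planes in [Kl, Y1]. For Deligne–Mostow lattices, the maps $f$ are the modular embeddings of Cohen–Wolfart [CW], and Kappes–Möller [KM] use the associated intersection numbers as commensurability invariants. The differential invariant in §4 goes back to Halphen.

## 2. Galois conjugates

Let $n\ge2$, $N=n+1$ and $\mathbb B=\mathbb B^n\subset\mathbb P^n$. Let $\widetilde\Gamma\subset \mathrm{SU}(n,1)$ be the preimage of $\Gamma$. Write $K\in H^2(X,\mathbb Z)$ for the canonical class, and $\omega$ for the invariant Kähler form on $\mathbb B$ that is the Chern form of $K_{\mathbb B}$. Hirzebruch proportionality gives

$$K^n=(-1)^nN^n\chi(\mathcal O_X),\qquad e(X)=N\chi(\mathcal O_X).\tag{1}$$

An automorphism $\sigma$ of the field $\mathbb C$ acts on matrices entry by entry. By Borel density, the image under $\sigma$ of any finite index subgroup of $\widetilde\Gamma$ is Zariski dense in $\mathrm{SL}_N(\mathbb C)$.

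We use the following known results.

**(F1)** *If $\Gamma$ is not arithmetic, there is $\sigma\in\mathrm{Aut}(\mathbb C)$ such that $\sigma(\widetilde\Gamma)$ is unbounded and $\sigma(\operatorname{tr}\mathrm{Ad}\,\gamma)\ne\operatorname{tr}\mathrm{Ad}\,\gamma$ for some $\gamma\in\Gamma$.*

Indeed, by [BU, Theorem 1.3.1], which rests on [EG], the adjoint traces are algebraic integers and generate a totally real number field. The Mostow–Vinberg criterion ([DM, Corollary 12.2.8], [BU, Theorem 2.3.1]) gives a non-identity real embedding of this field at which the algebraic group determined by $\Gamma$ is non-compact. Extend it to $\sigma$. A Zariski dense subgroup of a non-compact simple real group is unbounded.

**(F2)** *Let $Y$ be a projective manifold. A Zariski dense representation $\pi_1(Y)\to\mathrm{SL}_N(\mathbb C)$ with $H^1(\pi_1(Y),\mathfrak{sl}_N)=0$ underlies a polarized complex variation of Hodge structure* [Si, Lemma 4.5]. *Its Hodge decomposition is unique up to a shift of indices* [Del, Proposition 1.13].

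**(F3)** *The top Hodge bundle $F$ of a polarized complex variation is Griffiths semipositive. Its first Chern form vanishes identically only if $F$ is a flat subbundle* [Gr].

**From now until the end of §5, assume that $\Gamma$ is not arithmetic, and fix $\sigma$ as in (F1).** Let $\widetilde\Gamma$ act on $V=\mathbb C^N$ through $\sigma$.

**Lemma 1.** *The flat bundle $\mathbb B\times V$ carries a $\widetilde\Gamma$-equivariant polarized complex variation of Hodge structure $E^0\oplus\dots\oplus E^w$, with $w\ge1$ and all $E^p\neq0$.*

*Proof.* By Selberg's lemma, $\widetilde\Gamma$ has a torsion-free normal subgroup $\Gamma_1$ of finite index. It injects into $\Gamma$, and $X_1=\Gamma_1\backslash\mathbb B$ is a finite Galois cover of $X$.

By Weil's rigidity theorem, $H^1(\Gamma_1,\mathfrak{sl}_N(\mathbb C))=0$ for the tautological representation. This vanishing is preserved by $\sigma$. So (F2) gives a $\Gamma_1$-equivariant polarized variation on $\mathbb B\times V$.

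By irreducibility and Griffiths transversality, the indices of the non-zero Hodge bundles form an interval. We normalize it to be $[0,w]$. If $w=0$, the polarization is definite and $\sigma(\widetilde\Gamma)$ is bounded. Hence $w\geq1$.

Let $\gamma\in\widetilde\Gamma$. Since $\gamma$ normalizes $\Gamma_1$, the subspaces $\sigma(\gamma)^{-1}E^p_{\gamma b}$, for $b\in\mathbb B$, define another $\Gamma_1$-equivariant polarized variation. It has the same set of indices, so by (F2) it equals the first one. By irreducibility, $\sigma(\gamma)$ multiplies the polarization by a constant. This constant is positive because the Hodge decomposition is preserved, and it is $1$ because $\det\sigma(\gamma)=1$. ∎

Put $r_p=\operatorname{rank}E^p$. We say that the variation has *ball type* if $w=1$ and $\{r_0,r_1\}=\{1,n\}$.

Suppose it has ball type. After passing to the dual if necessary, the top Hodge bundle is a holomorphic line subbundle. The polarization is definite on this line and has the opposite sign on its orthogonal complement. In a suitable basis the period map is therefore a holomorphic map

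$$f:\mathbb B\to\mathbb B,\qquad f(\gamma b)=\rho(\gamma)f(b).$$

Here $\rho:\Gamma\to\mathrm{PU}(n,1)$ is conjugate in $\mathrm{PGL}_N(\mathbb C)$ to $\gamma\mapsto\sigma(\gamma)$ or to $\gamma\mapsto{}^t\sigma(\gamma)^{-1}$. In particular, $\rho$ is faithful and Zariski dense.

The line bundle $f^*K_{\mathbb B}$ descends to $X$. Let $M\in H^2(X,\mathbb Z)$ be its class.

**Proposition 2.** *Suppose the variation has ball type.*

(a) *The forms $\alpha=f^*\omega$ and $\beta=\omega-f^*\omega$ represent $M$ and $K-M$. Both are semipositive, and neither is identically zero.*

(b) *There is an integer $u$ prime to $N$ with $M-uK\in N\cdot H^2(X,\mathbb Z)$.*

*Proof.* (a) The form $\alpha$ is semipositive. It is non-zero because $\rho(\Gamma)$ fixes no point, so $f$ is not constant. The Schwarz–Pick lemma for the ball gives $f^*\omega\le\omega$, so $\beta\ge0$.

If $\beta\equiv0$, then $df$ is an isometry, and $f\in\mathrm{PU}(n,1)$ by Cartan's uniqueness theorem. Then $\rho(\gamma)=f\gamma f^{-1}$. Since $\operatorname{tr}\mathrm{Ad}\,\rho(\gamma)=\sigma(\operatorname{tr}\mathrm{Ad}\,\gamma)$, this contradicts the choice of $\sigma$.

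(b) Choose a good cover $\{U_i\}$ of $X$ and sections $s_i:U_i\to\mathbb B$ of the covering map. Write $s_i=\gamma_{ij}s_j$, and lift $\gamma_{ij}$ to $g_{ij}\in\widetilde\Gamma$. Then
$$\varepsilon_{ijk}=g_{ij}g_{jk}g_{ik}^{-1}$$
is a cocycle with values in the group $\mu_N$ of $N$-th roots of unity.

Put $v_i=(s_i,1):U_i\to\mathbb C^N$, and define holomorphic units $t_{ij}$ by $g_{ij}v_j=t_{ij}v_i$. Then
$$t_{ij}t_{jk}t_{ik}^{-1}=\varepsilon_{ijk}.$$
The isomorphism $K_{\mathbb P^n}\cong\mathcal O(-1)^{\otimes N}$ is $\mathrm{SL}_N$-equivariant, so $(t_{ij}^N)$ is a cocycle for $K_X$. Thus $[\varepsilon]$ is the image of $K_X$ under the Kummer boundary map $H^1(X,\mathcal O^*)\to H^2(X,\mu_N)$. For a fixed identification $\mu_N\cong\mathbb Z/N$, this map is $c_1$ modulo $N$.

Repeat the computation with $f\circ s_i$ in place of $s_i$. As lifts of $\rho(\gamma_{ij})$ take $\sigma(g_{ij})$ or ${}^t\sigma(g_{ij})^{-1}$, conjugated by a fixed matrix. It follows that $M$ modulo $N$ is the class of $\sigma(\varepsilon)^{\pm1}$. On $\mu_N$, the map $\zeta\mapsto\sigma(\zeta)^{\pm1}$ is $\zeta\mapsto\zeta^u$ for some $u$ prime to $N$. Hence $M-uK$ vanishes in $H^2(X,\mathbb Z/N)$, which proves (b). ∎

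## 3. Proof of Theorem B

Here $N=n+1$ is odd.

**Proposition 3.** *Under hypothesis 1 of Theorem B, the variation has ball type.*

*Proof.* Regard $E^p$ as a graded piece of the Hodge filtration, hence as a holomorphic bundle on $X_1$. By Lemma 1, its rational Chern classes are invariant under the Galois group of $X_1\to X$. So they come from Hodge classes on $X$, and
$$c(E^p)=P_p(K),\qquad P_p\in\mathbb Q[t],\quad P_p(0)=1,\quad \deg P_p\le r_p\le n .$$
A flat bundle has trivial rational Chern classes, and $K^i\ne0$ for $i\le n$. Since $\sum r_p=N$, we obtain an identity of polynomials

$$\prod_{p=0}^w P_p(t)=1+\lambda t^N,\qquad\lambda\in\mathbb Q.\tag{2}$$

Let $F=E^w$. By (F3) and irreducibility, $F$ is nef and the linear coefficient of $P_w$ is positive. Hence $\lambda\ne0$, and so $\deg P_p=r_p$ for all $p$.

*Step 1: $\lambda$ is the $N$-th power of a rational number.* Let $\mu$ be the real $N$-th root of $\lambda$. Then
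$$1+\lambda t^N=\prod_{\zeta^N=1}(1+\zeta\mu t).$$
The linear coefficient of $P_w$ is a non-zero rational number, and it equals $\mu$ times a sum of $N$-th roots of unity. So $\mu$ lies in a cyclotomic field, and $\mathbb Q(\mu)$ is a real Galois extension of $\mathbb Q$. Every conjugate of $\mu$ is therefore a real root of $x^N=\lambda$. There is only one such root, so $\mu\in\mathbb Q$.

*Step 2: $r_w\in\{1,n\}$.* Put
$$a(s)=P_w(s/|\mu|),\qquad b(s)=\prod_{p<w}P_p(-s/|\mu|).$$
The coefficients of $a$ and $b$ are rational numbers and algebraic integers, so $a,b\in\mathbb Z[s]$. Their degrees are $r_w$ and $N-r_w$, both at most $n$. By (2),
$$a(s)\,b(-s)=1+\epsilon s^N,\qquad \epsilon=\operatorname{sign}\mu .$$

In cohomology, $a(|\mu|K)=c(F)$ and $b(|\mu|K)=c(F^*)^{-1}$. The homogeneous components of both classes are Schur polynomials in the Chern classes of the nef bundle $F$. They therefore have non-negative degree with respect to $K$ [DPS, Theorem 2.5]. So all coefficients of $a$ and $b$ are non-negative integers. Both constant terms are $1$, and the two linear coefficients are equal and positive.

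If $\epsilon=1$, then $a(1)b(-1)=2$. Hence $a(1)\le2$, which forces $a=1+s$ and $r_w=1$.

If $\epsilon=-1$, then $a(-1)b(1)=2$. In the same way $b=1+s$, and $r_w=n$.

*Step 3.* Applying Step 2 to the dual variation gives $r_0\in\{1,n\}$. We cannot have $r_0=r_w=1$, because $1+\lambda t^N$ has exactly one real root and that root is simple. So one of $r_0,r_w$ equals $n$. The other then equals $1$, and $w=1$. ∎

*Proof of Theorem B.* By hypothesis 1, the Néron–Severi group modulo torsion is generated by an ample class $H$. Write $K=kH$ and $M=mH$ modulo torsion. By (1),
$$k^nH^n=N^n\chi(\mathcal O_X).$$
For each prime $p$, hypothesis 2 gives $n\,v_p(k)<n\,v_p(N)+n$. Hence $k$ divides $N$.

By Proposition 2(b), $m\equiv uk\pmod N$, so $k$ divides $m$. On the other hand, integrating $\alpha$ and $\beta$ against $\omega^{n-1}$ gives $0<m<k$, by Proposition 2(a). This is a contradiction, so $\Gamma$ is arithmetic. ∎

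## 4. Period maps of surfaces are dominant

In §§4–5 we take $n=2$ and make no assumption on the cohomology of $X$.

**Proposition 4.** *Let $\rho:\Gamma\to\mathrm{PGL}_3(\mathbb C)$ be faithful and Zariski dense. Then every $\rho$-equivariant holomorphic map $g:\mathbb B\to\mathbb P^2$ has generic rank $2$.*

*Proof.* The Zariski closure of $g(\mathbb B)$ is invariant under $\rho(\Gamma)$, so it is $\mathbb P^2$. In particular $g$ is not constant.

Suppose $g$ has generic rank $1$. We will use a differential invariant of the image curve to show that the fibres of $g$ project to algebraic curves in $X$.

Affine coordinates on $\mathbb P^2$ pull back to non-constant meromorphic functions $x,y$ on $\mathbb B$ with $dx\wedge dy=0$. Near a general point $b_0$ we have $y=\varphi(x)$, for a holomorphic function $\varphi$ of one variable.

Define meromorphic functions on $\mathbb B$ by $y_0=y$ and $dy_i=y_{i+1}\,dx$. This is possible by induction: $y_i=\varphi^{(i)}(x)$ near $b_0$, so $dy_i\wedge dx$ vanishes near $b_0$, hence everywhere.

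Let $J$ be the variety of $7$-jets of unparametrized smooth curve germs in $\mathbb P^2$. It is irreducible of dimension $9$, and the jets of graphs form an open subset $\mathbb C^9$. The meromorphic map
$$j=(x,y_0,\dots,y_7):\mathbb B\dashrightarrow J$$
sends a general point $b$ to the jet at $g(b)$ of the image of the germ $(\mathbb B,b)$. It is therefore $\rho$-equivariant.

*Step 1. Put $c(t)=(t,\varphi(t),\dots,\varphi^{(7)}(t))\in J$. For general $t$, the map $\Phi(A,t)=A\cdot c(t)$, with $A\in \mathrm{PGL}_3(\mathbb C)$, is a local biholomorphism at $(1,t)$.*

View $v\in\mathfrak{sl}_3$ as a vector field $\xi\partial_x+\eta\partial_y$ on $\mathbb P^2$, and set
$$Q_v(t)=\eta(t,\varphi(t))-\xi(t,\varphi(t))\,\varphi'(t).$$
By analytic continuation, $Q_v\equiv0$ if and only if the section $(v\circ g)\wedge dg$ of $\Omega^1_{\mathbb B}\otimes g^*\Lambda^2T_{\mathbb P^2}$ vanishes on all of $\mathbb B$.

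The elements $v$ with this property form a subspace invariant under $\mathrm{Ad}\,\rho(\Gamma)$, hence an ideal of $\mathfrak{sl}_3$. This ideal is proper, because $\mathfrak{sl}_3$ spans every tangent plane of $\mathbb P^2$. So it is zero. Thus, for a basis $v_1,\dots,v_8$ of $\mathfrak{sl}_3$, the functions $Q_{v_1},\dots,Q_{v_8}$ are linearly independent. Their Wronskian $W(t)$ is then not identically zero.

The time-$\tau$ flow of $v$ carries the graph of $\varphi$ to the graph of $\varphi+\tau Q_v+O(\tau^2)$. It moves the abscissa $t$ to $t+\tau\xi+O(\tau^2)$. Hence, at $(1,t)$,
$$d\Phi(v)=\xi\,c'(t)+\bigl(0,Q_v(t),Q_v'(t),\dots,Q_v^{(7)}(t)\bigr),\qquad d\Phi(\partial_t)=c'(t).$$
The first coordinate of $c'(t)$ is $1$. So the Jacobian of $\Phi$ is $\pm W(t)$, which proves Step 1.

*Step 2. There is a non-constant $\Gamma$-invariant meromorphic function $h$ on $\mathbb B$ with $dh\wedge dx=dh\wedge dy=0$.*

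Since $\dim\mathrm{PGL}_3=8<\dim J$, Rosenlicht's theorem [Ro] gives a non-constant invariant rational function $I$ on $J$. Its domain of regularity is an invariant dense open set.

By Step 1, the $\mathrm{PGL}_3$-translates of the curve $c$ fill a Euclidean open subset of $J$. Hence $I$ is regular at $c(t)$ for general $t$, and $I(c(t))$ is not constant. Take $h=I\circ j$. It is invariant because $j$ is equivariant, and near $b_0$ it is a non-constant function of $x$.

*Step 3. Conclusion.* The function $h$ descends to a rational function on $X$. Resolve its indeterminacy by blow-ups $X'\to X$ and take the Stein factorization. Let $C$ be a general fibre, which is a smooth connected curve.

The image $\Delta$ of $\pi_1(C)$ in $\pi_1(X')=\Gamma$ is a normal subgroup. Indeed, the image of $\pi_1(C)$ is normal in the fundamental group of the union of the smooth fibres, and that group surjects onto $\pi_1(X')$.

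By Step 2, the composite of $g$ with a lift $\widetilde C\to\mathbb B$ of $C\to X$ is constant. So $\rho(\Delta)$ fixes a point of $\mathbb P^2$. The fixed locus of $\rho(\Delta)$ is then non-empty, Zariski closed and $\rho(\Gamma)$-invariant, so it is all of $\mathbb P^2$. As $\rho$ is faithful, $\Delta=1$.

The non-constant map $C\to X$ therefore lifts to a holomorphic map $C\to\mathbb B$. This is impossible because $C$ is compact. ∎

**Corollary 5.** *For $n=2$ the variation of Lemma 1 has ball type, and $f$ has generic rank $2$.*

*Proof.* The only other possibility for the Hodge ranks is $(1,1,1)$. In that case $b\mapsto E^2_b$ is an equivariant holomorphic map to $\mathbb P^2$. By Griffiths transversality its differential takes values in $\mathrm{Hom}(E^2,E^1)$, so it has rank at most $1$. This contradicts Proposition 4. The assertion about $f$ also follows from Proposition 4. ∎

## 5. Proof of Theorem A

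The Jacobian of $f$ is a non-zero invariant section of $K_{\mathbb B}\otimes f^*K_{\mathbb B}^{-1}$. It defines an effective divisor $D$ on $X$, with class $K-M$.

**Proposition 6.** *We have $M^2>0$, $M\cdot D>0$ and $D^2>0$.*

*Proof.* By Corollary 5, $\alpha$ is positive definite on a dense open set. The form $\beta$ is semipositive and not identically zero. Hence
$$M^2=\int_X\alpha^2>0,\qquad M\cdot D=\int_X\alpha\wedge\beta>0.$$
In particular $D\ne0$. Also $D\cdot C=\int_C\beta\ge0$ for every curve $C$, so $D^2\ge0$.

Suppose $D^2=0$. Then $D\cdot C=0$ for each component $C$ of $D$, so $\beta$ restricts to zero on each component.

Let $Z\subset\mathbb B$ be the reduced critical locus of $f$. For $b\in Z$, let $L_b$ be the null space of the semipositive Hermitian form $\beta_b$. For $v\in L_b$ and $v'\in\ker df_b$ we have
$$\langle v,v'\rangle=\langle df(v),df(v')\rangle=0 .$$
Since $\ker df_b\neq0$, this shows that $\dim L_b\le1$ at every point of $Z$.

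At a smooth point $b$ of $Z$ we have $T_bZ\subset L_b$. Hence
$$L_b=T_bZ,\qquad \ker df_b=(T_bZ)^\perp .$$
So along the smooth locus of $Z$, the orthogonal complement of $TZ$ in $T_{\mathbb B}$ is a holomorphic subbundle. This means that the second fundamental form of $Z$ vanishes. Each irreducible component of $Z$ is thus a complex geodesic, that is, the intersection of $\mathbb B$ with a line.

By continuity, the tangent line of such a component lies in $L_b$ at each of its points $b$. Distinct lines through a point have distinct tangents, and $\dim L_b\le 1$. So the components of $Z$ are disjoint, and the support of $D$ is smooth.

Let $C$ be a component of $D$, of multiplicity $\nu$. Its normal bundle is isomorphic to the holomorphic line subbundle $\ker df\subset T_X|_C$. This subbundle has negative degree, because $X$ has negative holomorphic bisectional curvature. Therefore $D\cdot C=\nu\, C^2<0$, a contradiction. ∎

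*Proof of Theorem A.* We show that a non-arithmetic $\Gamma$ has $\chi=\chi(\mathcal O_X)\ge4$. Put
$$m=M^2,\qquad t=M\cdot D,\qquad d=D^2 .$$
These are positive integers by Proposition 6. By (1) and the Hodge index theorem,
$$m+2t+d=K^2=9\chi,\qquad md\le t^2 .$$

By Proposition 2(b), $M\equiv\pm K$ modulo $3H^2(X,\mathbb Z)$. So $M$ and $D$ are both congruent to multiples of $K$. As $3\mid K^2$, the numbers $m,t,d$ are divisible by $3$. Moreover $t=K\cdot M-M^2$ is even, by Riemann–Roch. Thus $6\mid t$.

Suppose $t=6$. There are two cases.

* If $M\equiv K$, then $D$ is divisible by $3$, so $9\mid d$. Then $m=9\chi-12-d\equiv6\pmod 9$. This gives $md\ge54>36=t^2$, a contradiction.
* If $M\equiv-K$, then $M-D=2M-K$ is divisible by $3$. So $9$ divides $(M-D)^2=K^2-4t=9\chi-24$, which is false.

Hence $t\ge12$, and $9\chi\ge3+24+3=30$. Therefore $\chi\ge4$. ∎

**Remark.** For $\chi=4$ the same conditions leave the single possibility $(M^2,\,M\cdot D,\,D^2)=(3,12,9)$. We do not know whether it occurs, and we do not claim that the bound in Theorem A is sharp.

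## 6. Proofs of the corollaries

We quote three classification results.

**(F4)** [PY1, PY2] *Arithmetic fake projective spaces exist exactly in dimensions $2$ and $4$. Each of them has $H_1(X,\mathbb Z)\ne0$.*

**(F5)** ([Deb2], building on [LW]) *A compact Kähler manifold of dimension $n\le6$ with the integral cohomology ring of $\mathbb P^n$ is either $\mathbb P^n$ or a ball quotient of dimension $4$ or $6$.*

**(F6)** [PY1, CS1, CS2] *An arithmetic ball quotient surface with Euler number $3$ is a fake projective plane or, up to complex conjugation, the Cartwright–Steger surface. The latter has $q=1$.*

Result (F6) is the outcome of the enumeration of the maximal arithmetic lattices of admissible covolume and of their torsion-free subgroups of the appropriate index. That this enumeration covers more than fake projective planes is recorded in [BY, Introduction] and [Y3]. We use it only for lattices already proved to be arithmetic.

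*Proof of Corollary C.* A fake projective space has Euler number $n+1$. By (1), $\chi(\mathcal O_X)=1$, and $n$ is even because $K^n>0$. Each $H^{2i}(X,\mathbb Q)$ is spanned by $K^i$. So Theorem B applies, and (F4) gives the list of dimensions. ∎

*Proof of Corollary D.* A ball quotient with the integral homology of $\mathbb P^n$ is arithmetic by Corollary C. It has $H_1(X,\mathbb Z)=0$, which contradicts (F4). The second assertion now follows from (F5). ∎

*Proof of Corollary E.* A minimal surface of general type with $\chi=1$ and $K^2=9$ is a ball quotient with Euler number $3$, by the theorems of Yau and Miyaoka (see [BHPV]). It is arithmetic by Theorem A, so $q\le1$ by (F6).

The rest of the table is known. One has $1\le K^2\le9$, and $K^2\ge2p_g$ for irregular surfaces [Deb1]. By Beauville's appendix to [Deb1], $q\le4$, with equality only for a product of two curves of genus $2$. The case $q=3$ is classified in [HP, Pi]. For existence, see [BCP] when $q=0$, [Ri] and [CS1] when $q=1$, and [CF, Table 3] when $q=2$. ∎
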